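# Second derivative estimates for Monge–Ampère equations with measurable densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every compact Kähler manifold, a solution of the complex Monge–Ampère equation whose density is bounded away from zero and infinity belongs to $W^{2,p}$, for an explicit $p>1$. This is the complex analogue of the theorem of De Philippis–Figalli–Savin and Schmidt. For the real equation we determine the optimal exponent in that theorem in every dimension, including the weak endpoint. Both proofs replace the usual covering argument by a family of global envelopes.

## 1. Introduction

Throughout, $n\ge2$, $0<\lambda<\Lambda$, and
$$K=\frac\Lambda\lambda,\qquad P=\frac{\sqrt K+1}{\sqrt K-1}.$$

### Previous results

Let $u$ be a strictly convex solution of $\det D^2u=f$, with $\lambda\le f\le\Lambda$. Caffarelli proved that $u\in C^{1,\alpha}_{loc}$, and that $u\in W^{2,p}_{loc}$ for all finite $p$ if $f$ is continuous [3]. For measurable $f$, De Philippis and Figalli proved $u\in W^{2,1}_{loc}$ [6]. De Philippis–Figalli–Savin [7] and Schmidt [15] improved this to $W^{2,1+\varepsilon}_{loc}$ for a small $\varepsilon(n,K)$. Recently Lu, Yan, Yu and Zhou [12] found the optimal result for $n=2$, namely $D^2u\in L^{P,\infty}_{loc}$. Their proof uses a linear equation that is special to the plane. To my knowledge, the optimal exponent was unknown for $n\ge3$.

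Now let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$, with a smooth positive volume form $dV$. Consider
$$\omega_\varphi^n=f\,dV,\qquad \omega_\varphi:=\omega+i\partial\bar\partial\varphi\ge0,\qquad \min_X\varphi=0.\tag{1}$$
For bounded $f$ the solution is Hölder continuous, by work of Kołodziej [10]. See [17] for the optimal Hölder exponent with $L^q$ densities. The second order estimates that I know of require regularity or smallness of $f$:

- Chen and He [4] treat $\log f\in W^{1,q}$ with $q>2n$.
- Cheng and Xu [5] obtain $W^{2,p}$ when $|\omega_\varphi^n/\omega^n-1|<\varepsilon(n,p,\omega)$.
- The recent paper [18] obtains $C^{2,\alpha}$ for positive $f\in C^\alpha$. See [19] for an extension.

For measurable $f\in[\lambda,\Lambda]$ it appears to have been open even whether the current $\omega_\varphi$ can have a singular part. The proofs in [6, 7, 15] use the geometry of sections of convex functions, which has no known counterpart for general solutions of (1).

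### New results

**Theorem 1.** *Let $\varphi$ be the continuous solution of (1), with $f$ measurable and $\lambda\le f\le\Lambda$. Put*
$$L=\min\{n,\log K\},\qquad p=1+\frac1{10\sqrt{KL(L+1)}}.$$
*Then $\|\varphi\|_{W^{2,p}(X)}\le C$, where $C$ depends only on $X,\omega,\lambda,\Lambda$ and $\|\log(dV/\omega^n)\|_{C^2}$.*

The exponent does not depend on $\omega$ or $dV$. It exceeds $1$ by an amount bounded below independently of $n$, and it tends to infinity as $K\to1$.

**Corollary.** *If $f$ is continuous and positive, then $\varphi\in W^{2,p}(X)$ for every $p<\infty$.*

Indeed, for any $K>1$ there is a smooth $f_0$ with $1\le f/f_0\le K$, and Theorem 1 applies with the volume form $f_0\,dV$. Combined with the local theorem of Li–Li–Zhang [11], the corollary also recovers the $C^{2,\alpha}$ regularity of [18].

**Theorem 2.** *Let $U\subset\mathbb R^n$ be open and convex, with $B_1\subset U\subset B_n$. Let $u\in C(\overline U)$ be a convex Alexandrov solution of $\det D^2u=f$, with $\lambda\le f\le\Lambda$ and $u=0$ on $\partial U$. For every open $U'\Subset U$ we have $u\in W^{2,p}(U')$ for all $p<P$, and*
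$$|\{|D^2u|>t\}\cap U'|\le Ct^{-P}\qquad(t>0),$$
*where $C$ depends only on $n,\lambda,\Lambda$ and $\operatorname{dist}(U',\partial U)$.*

By normalizing sections, every strictly convex solution in any domain therefore satisfies $D^2u\in L^{P,\infty}_{loc}$.

**Optimality.** By [12, Theorem 1.2], there is a strictly convex $u_0\in C^1(\mathbb R^2)$, equal to $|x|^2/2$ outside the unit square, with $K^{-1/2}\le\det D^2u_0\le K^{1/2}$ and $D^2u_0\notin L^P_{loc}$. Adding $\sum_{j\ge3}x_j^2/2$ shows that Theorem 2 is sharp in every dimension.

The periodic extension of $u_0-|x|^2/2$, viewed as a function of $(\operatorname{Re}z_1,\operatorname{Re}z_2)$ on a flat torus, shows that Theorem 1 fails with $p=P=1+2/(\sqrt K-1)$. So for fixed $n$, the order $K^{-1/2}$ of $p-1$ in Theorem 1 is optimal as $K\to\infty$. I do not determine the exact exponent in the complex case. Theorem 1 has no purely local version, even for $f=1$, by the examples in [13].

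### Method

The guiding idea comes from Mooney's proof of the Krylov–Safonov theorem [14]. He replaces localization and covering by global envelopes indexed by an opening, and measures the whole non-contact set at once. We do the same, with envelopes adapted to the equation.

For Theorem 1, the envelope is essentially the least function above $\varphi$ whose Laplacian is at most $t$. This is a classical obstacle problem, also known as partial balayage. The key fact is that this envelope inherits the lower bound on the Monge–Ampère density. We prove it by penalization, in the spirit of Berman [2], using the Aubin–Yau inequality to control the determinant from the trace.

For Theorem 2, we use a Monge–Ampère envelope in $n-1$ variables. The partial Legendre transform and the final differential inequality follow the planar argument of [12]. The new ingredient is Lemma 6, which replaces the linear structure used there.

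## 2. An envelope on a Kähler manifold

Write $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$. We use three standard results.

**(A)** (Yau [16, Theorem 4].) Let $\Phi(x,r)>0$ be smooth on $X\times\mathbb R$ and nondecreasing in $r$. Suppose that $\int\Phi(x,r_0)\,\omega^n=\int\omega^n$ for some $r_0$. Then $\omega_\varphi^n=\Phi(x,\varphi)\,\omega^n$ has a smooth solution with $\omega_\varphi>0$.

**(B)** (Kołodziej [10].) For bounded $f\ge0$ of the correct total mass, (1) has a unique continuous solution. For some $\alpha>0$, its $C^\alpha$ norm is bounded in terms of $X$, $\omega$ and $\sup(f\,dV/\omega^n)$.

**(C)** (Aubin–Yau [1, 16]; see [9].) There is $B=B(X,\omega)$ such that every Kähler form $\omega'$, with Laplacian $\Delta'$, satisfies
$$\Delta'\log\operatorname{tr}_\omega\omega'\ge-\frac{\operatorname{tr}_\omega\operatorname{Ric}(\omega')}{\operatorname{tr}_\omega\omega'}-B\operatorname{tr}_{\omega'}\omega .$$

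Replacing $dV$ by $\lambda\,dV$, we assume $1\le f\le K$. Write $dV=e^h\omega^n$.

It suffices to prove Theorem 1 for smooth $\varphi$ with $\omega_\varphi>0$. Indeed, approximate $f$ in $L^1$ by smooth functions with the same bounds and the same mass, for instance by the heat semigroup that is symmetric with respect to $dV$. By (A), (B) and the continuity of the Monge–Ampère operator under uniform limits, the corresponding smooth solutions converge uniformly to $\varphi$. A uniform $W^{2,p}$ bound passes to the limit. From now on $\varphi$ is smooth.

If $\omega'^n=F\,dV$, then $\operatorname{Ric}(\omega')=\operatorname{Ric}(\omega)-i\partial\bar\partial(h+\log F)$. Also $1/\operatorname{tr}_\omega\omega'\le\operatorname{tr}_{\omega'}\omega$. By (C), we can therefore fix $A\ge1+\sup|\Delta h|$, depending only on $X,\omega,\|h\|_{C^2}$, such that
$$\frac{\Delta\log F}{\operatorname{tr}_\omega\omega'}\le\Delta'\log\operatorname{tr}_\omega\omega'+(A-1)\operatorname{tr}_{\omega'}\omega\tag{2}$$
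for every Kähler form $\omega'$.

**Lemma 3.** *For every $\delta>0$ there is $T$, independent of $\varphi$, with the following property. For each $t\ge T$ there is $\psi\in\bigcap_{q<\infty}W^{2,q}(X)$ such that:*

*(a) $\varphi\le\psi\le\varphi+\delta$;*

*(b) $\operatorname{tr}_\omega\omega_\psi\le te^{A\psi}$ a.e., with equality a.e. on $\{\psi>\varphi\}$;*

*(c) $\omega_\psi>0$ and $\omega_\psi^n\ge dV$ a.e.*

*Proof.* Let $\theta(r)=e^r/(1+e^r)$. Then $(\log\theta)'=1-\theta$ and $(\log\theta)''\le0$. For $\varepsilon>0$ and $\sigma\in[0,1]$, consider
$$n+\Delta\psi=te^{A\psi}\,\theta\Big(\frac{\psi-\sigma\varphi}{\varepsilon}\Big).\tag{3}$$
The right side has positive derivative in $\psi$. Large positive constants are supersolutions, and large negative constants are subsolutions. So (3) has a unique smooth solution. By the implicit function theorem it depends continuously on $\sigma$ in $C^2$. For $\sigma=0$ it is constant.

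*Step 1: a lower bound for the determinant.* Suppose that $\omega':=\omega_\psi>0$. Write $\omega'^n=F\,dV$ and $\omega_{\sigma\varphi}^n=f_\sigma\,dV$. We claim that, if $t\ge2n(nA)^{n-1}\max e^h$, then
$$F\ge(1+2A\varepsilon)^{-n}\min\{1,\min_X f_\sigma\}.\tag{4}$$

Work at a minimum point of $F$, where $\Delta\log F\ge0$. Put $\kappa=(1-\theta)/\varepsilon>0$, with $\theta$ evaluated as in (3). Taking logarithms in (3) gives
$$\Delta'\log\operatorname{tr}_\omega\omega'\le A(n-\operatorname{tr}_{\omega'}\omega)+\kappa(n-\operatorname{tr}_{\omega'}\omega_{\sigma\varphi}).$$
Hence, by (2),
$$\operatorname{tr}_{\omega'}\omega+\kappa\,(\operatorname{tr}_{\omega'}\omega_{\sigma\varphi}-n)\le nA.\tag{5}$$
If $\operatorname{tr}_{\omega'}\omega_{\sigma\varphi}\le n(1+2A\varepsilon)$, then (4) follows from the inequality $\operatorname{tr}_{\omega'}\omega_{\sigma\varphi}\ge n(f_\sigma/F)^{1/n}$.

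Otherwise (5) gives both $\kappa<1/(2\varepsilon)$ and $\operatorname{tr}_{\omega'}\omega\le nA$. The first inequality means $\theta>1/2$, so $\psi>\sigma\varphi\ge0$ and $\operatorname{tr}_\omega\omega'>t/2$. The second shows that all eigenvalues of $\omega'$ with respect to $\omega$ are at least $1/(nA)$. The largest is at least $t/(2n)$. Therefore
$$F\ge e^{-h}\frac t{2n}(nA)^{1-n}\ge1,$$
and (4) is proved.

The set of $\sigma$ for which $\omega_\psi>0$ is open and contains $0$. It is closed by (4), because the $f_\sigma$ have a common positive lower bound. So it contains $1$. The solution $\psi_\varepsilon$ for $\sigma=1$ thus satisfies
$$\omega_{\psi_\varepsilon}>0,\qquad\omega_{\psi_\varepsilon}^n\ge(1+2A\varepsilon)^{-n}dV.\tag{6}$$

*Step 2: the limit $\varepsilon\to0$.* By (B) and mollification, there is a smooth $\chi$ with $\varphi\le\chi\le\varphi+\delta$ and $\Delta\chi\le C_\delta$, where $C_\delta$ is independent of $\varphi$. At a positive maximum of $\psi_\varepsilon-\chi$, equation (3) would give $t/2<n+C_\delta$. So $\psi_\varepsilon\le\varphi+\delta$ once $t\ge2(n+C_\delta)$.

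At a minimum of $\psi_\varepsilon-\varphi$ we have
$$0<\min_X(n+\Delta\varphi)\le te^{A(\max\varphi+\delta)}\,\theta\Big(\frac{\psi_\varepsilon-\varphi}\varepsilon\Big).$$
Hence $\psi_\varepsilon\ge\varphi-C(\varphi,t,\delta)\,\varepsilon$.

Thus $\psi_\varepsilon$ and $\Delta\psi_\varepsilon$ are bounded as $\varepsilon\to0$. A subsequence converges uniformly, and weakly in every $W^{2,q}$, to a function $\psi$. Properties (a) and (b) follow from the bounds above and (3). The set of positive Hermitian matrices with determinant at least a given positive number is closed and convex. So (6) passes to the weak limit and gives (c). ∎

## 3. Proof of Theorem 1

Put
$$s=e^{-A\varphi}\operatorname{tr}_\omega\omega_\varphi,\qquad G(r)=\frac{(r-1)_+^2}{2r}\quad(r>0).$$
The function $G$ is nondecreasing, and $G(r)\le r$. Also $G(r)\le r-1-\log r$, since $\log r\le\frac12(r-1/r)$ for $r\ge1$.

**Lemma 4.** *For every $\eta>0$ there is $T$, independent of $\varphi$, such that for each $t\ge T$ there is an open set $\Omega$, containing $\{s>t\}$ up to a null set, with*
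$$\int_\Omega\Big(\frac st-1-\eta\Big)dV\le0,\qquad\int_\Omega\Big(G\Big(\frac ts\Big)-L\Big)f\,dV\le0.\tag{7}$$

*Proof.* Choose $\delta>0$ with $e^{A\delta}\le(1+\eta)(1-A\delta)$, and take $\psi$ from Lemma 3. Let $v=\psi-\varphi$ and $\Omega=\{v>0\}$. The second derivatives of $v$ vanish a.e. on $\{v=0\}$. So (b) gives $s\le t$ a.e. outside $\Omega$.

By the choice of $A$,
$$\Delta e^{h-A\varphi}\ge e^{h-A\varphi}(\Delta h+An-A\operatorname{tr}_\omega\omega_\varphi)\ge-Ase^h.$$
Using (b) and integrating by parts, we obtain
$$\int_\Omega(te^{Av}-s)\,dV=\int_Xe^{h-A\varphi}\,\Delta v\;\omega^n\ge-A\int_Xvs\,dV\ge-A\delta\int_\Omega s\,dV.$$
Since $v\le\delta$, this gives the first inequality in (7).

Let $a_1\ge\dots\ge a_n>0$ be the eigenvalues of $\omega_\psi$ with respect to $\omega_\varphi$. By Stokes' theorem, $\int_Xi\partial\bar\partial v\wedge\omega_\varphi^{n-1}=0$. That is,
$$\int_\Omega\Big(\sum_ja_j-n\Big)f\,dV=0.\tag{8}$$
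By (c), $\prod a_j\ge1/K$. Therefore
$$\sum_ja_j-n=\sum_j(a_j-1-\log a_j)+\log\prod_ja_j\ge G(a_1)-\log K.$$
Also $\sum a_j-n\ge G(a_1)-n$. Thus $\sum a_j-n\ge G(a_1)-L$.

Finally, taking the trace of $\omega_\psi\le a_1\omega_\varphi$ and using (b) gives $a_1\ge t/s$ a.e. on $\Omega$. The second inequality in (7) now follows from (8). ∎

It remains to integrate (7) over $t$. Put
$$\gamma=\sqrt{KL(L+1)},\qquad r_0=1+4\sqrt{L(L+1)},\qquad R=1+4\gamma.$$
Then $p-1=1/(10\gamma)$, $r_0\le R$ and $r_0\le4(L+1)$.

If $G(r)\ge2L$, then $f(G(r)-L)\ge G(r)/2$. If $G(r)<2L$, then $r<r_0$ and $f(G(r)-L)\ge G(r)-KL$. Adding $\gamma$ times the first inequality in (7) to the second therefore gives $\int_\Omega b_\eta(t/s)\,dV\le0$, where
$$b_\eta(r)=\gamma\Big(\frac1r-1-\eta\Big)+\frac{G(r)}2-KL\,\mathbf 1_{\{r<r_0\}}.$$
Define $\beta_\eta=b_\eta$ on $(0,1)$ and $\beta_\eta=\min\{b_\eta,0\}$ on $[1,\infty)$. Since $\Omega$ contains $\{t/s<1\}$ up to a null set,
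$$\int_X\beta_\eta(t/s)\,dV\le0\qquad(t\ge T).\tag{9}$$

We have $\beta_\eta(r)\le\gamma/r$, and $\beta_\eta$ vanishes for large $r$, uniformly in $\eta\in[0,1]$. Let $M_\eta=\int_0^\infty r^{p-1}\beta_\eta(r)\,dr$. For $r\ge1$,
$$\gamma\Big(1-\frac1r\Big)-\frac{G(r)}2=\frac{r-1}r\cdot\frac{R-r}4.$$
On $[1,R]$ we have $p(r-1)/r\le4p\gamma/R\le1$. Also $R^{p-1}\le e^{4\gamma(p-1)}=e^{2/5}<3/2$. Hence
$$pM_0\ge\frac\gamma{p-1}-KLr_0^p-R^{p-1}\int_1^R\frac{R-r}4\,dr\ge10\gamma^2-\tfrac32\cdot4\gamma^2-\tfrac32\cdot2\gamma^2=\gamma^2 .$$
By dominated convergence we can fix $\eta=\eta(n,K)>0$ with $M_\eta>0$. This fixes $T$.

At every point of $X$,
$$\int_T^\infty t^{p-1}\beta_\eta(t/s)\,dt\ge M_\eta s^p-\frac{\gamma T^{p-1}}{p-1}\,s.$$
Multiply (9) by $t^{p-1}$ and integrate over $t\ge T$. Fubini's theorem applies because $s$ is smooth and positive. We obtain
$$M_\eta\int_Xs^p\,dV\le\frac{\gamma T^{p-1}}{p-1}\int_Xs\,dV\le C\int_X(n+\Delta\varphi)\,\omega^n=Cn\int_X\omega^n.$$
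Since $\varphi$ is bounded by (B), this bounds $\Delta\varphi$ in $L^p$. The Calderón–Zygmund estimate completes the proof. ∎

## 4. A convexity property of Monge–Ampère envelopes

We turn to the real equation, with new notation. Let $d=n-1$, let $\mathbb T=\mathbb R^d/(\ell\mathbb Z)^d$, and let $q(x)=a|x|^2+\text{const}$ with $a\ge1$. In this section $D^2$ is the Hessian in $x$, and all integrals are over $\mathbb T$.

Let $w(y,x)$ be smooth, for $y$ in a compact interval and $x\in\mathbb R^d$. Assume that $w-q$ is periodic in $x$ and that $D^2w>0$. Put
$$m=-w_{yy},\qquad\mu=\det D^2w.$$
Fix a smooth periodic function $\nu(x)$ with $0\le\nu\le1$. Recall that the cofactor matrix of a Hessian is divergence free. In particular, $\int\det D^2(q+g)=(2a)^d|\mathbb T|$ for every smooth periodic $g$.

The following functions $w-v_\varepsilon$ approximate the envelope of $w(y,\cdot)$ from below by convex functions with determinant at least $\nu$.

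**Lemma 5.** *For small $\varepsilon>0$ there is a smooth $v=v_\varepsilon(y,x)>0$, periodic in $x$, such that*
$$D^2(w-v)>0,\qquad\mu^\varepsilon:=\det D^2(w-v)=\nu+\frac\varepsilon v.\tag{10}$$
*The functions $v_\varepsilon(y,\cdot)$ are uniformly bounded and uniformly Lipschitz. If $b>0$ is smooth and periodic and $\nu+1/b>\mu$, then $v_\varepsilon\ge\varepsilon b$ for all small $\varepsilon$. The last statement also holds on each single fibre $\{y\}\times\mathbb T$.*

*Proof.* Let $b_0=(1-\frac1{2d})/\mu$. Choose a smooth $j>0$ on $\mathbb R$ with $j'<0$, $j(-\infty)=\infty$, and $j(r)=1/r$ for $r\ge\varepsilon\min b_0$.

For each $y$, solve $\det D^2(w-v)=\nu+\varepsilon j(v)$ by applying (A) on a flat complex torus with $x=\operatorname{Re}z$. The unknown potential is $w-q-v$. The mass condition holds for some constant, because $\int\nu<(2a)^d|\mathbb T|$. (For $d=1$ the equation is semilinear and is solved like (3).) The solution is unique by the maximum principle, so it does not depend on $\operatorname{Im}z$. It is smooth in $y$ by the implicit function theorem.

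At a negative minimum in $x$ of $v-\varepsilon b_0$ we would have
$$\nu+1/b_0<\det D^2(w-v)\le\det(D^2w-\varepsilon D^2b_0).$$
This is impossible for small $\varepsilon$. So $v\ge\varepsilon b_0$, and (10) holds. The same argument, applied to (10), handles any $b$.

Integrating (10) gives $\min_xv\le\varepsilon$. Since $v$ is periodic and $D^2v\le D^2w$, the uniform bounds follow. ∎

For $0\le s\le1$, put
$$w_s=w-(1-s)v,\qquad\mu_s=\det D^2w_s,\qquad\mathcal L_s\xi=\operatorname{cof}(D^2w_s):D^2\xi.$$
Thus $\mu_0=\mu^\varepsilon$, $\mu_1=\mu$ and $\partial_s\mu_s=\mathcal L_sv$. Each $\mathcal L_s$ is elliptic, symmetric and nonpositive on $L^2(\mathbb T)$. Define
$$I_\varepsilon(y)=\int\Big(\nu v+\varepsilon\log v-v\int_0^1\mu_s\,ds\Big)dx.$$

**Lemma 6.** *For small $\varepsilon$, all $y$ and every constant $\tau$,*
$$I_\varepsilon''+\int(m-\tau)(\mu^\varepsilon-\mu)\ge0.\tag{11}$$

*Proof.* By the symmetry of $\mathcal L_s$,
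$$\partial_y\int v\mu_s=\int\big(v_y\mu_s+(\partial_yw_s)\,\mathcal L_sv\big)=\partial_s\int(\partial_yw_s)\,\mu_s.$$
Together with (10), this gives $I_\varepsilon'=\int w_y(\mu_0-\mu_1)$. Since $\int(\mu_0-\mu_1)=0$, inequality (11) is equivalent to
$$-\int w_y\,\partial_y\mu_0\le-\int w_y\,\partial_y\mu_1.\tag{12}$$

Fix $y$. For periodic $\xi$ let $E_s(\xi)=-\int\xi\,\mathcal L_s\xi\ge0$. The matrix $\frac d{d\sigma}\big|_{\sigma=0}\operatorname{cof}D^2(w_s+\sigma\xi)$ is symmetric and divergence free. Writing $\det''$ for the second differential of the determinant, we therefore have
$$(\partial_sE_s)(\xi)=-\int\xi\,{\det}''(D^2w_s)[D^2\xi,D^2v]=-\int v\,{\det}''(D^2w_s)[D^2\xi,D^2\xi].$$
If $S>0$, $H$ is symmetric and $Z=S^{-1/2}HS^{-1/2}$, then
$${\det}''(S)[H,H]=\det S\,\big((\operatorname{tr}Z)^2-\operatorname{tr}Z^2\big)\le\Big(1-\frac1d\Big)\det S\,(\operatorname{tr}Z)^2.$$
Since $v>0$, it follows that
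$$(\partial_sE_s)(\xi)\ge-\Big(1-\frac1d\Big)\int\frac v{\mu_s}(\mathcal L_s\xi)^2.\tag{13}$$

Define
$$\rho_s=\frac{v^2}\varepsilon-\Big(1-\frac1d\Big)\,v\int_0^s\frac{d\sigma}{\mu_\sigma}.$$
By the concavity of $\det^{1/d}$, equation (10) and the bound $v\ge\varepsilon b_0$,
$$\mu_\sigma\ge\min\{\mu_0,\mu_1\}\ge\Big(1-\frac1{2d}\Big)\frac\varepsilon v.$$
So $\rho_s>0$ for $0\le s\le1$. Now set
$$Q(s)=\min_\xi\Big\{E_s(\xi)+\int\frac{(\xi-w_y)^2}{\rho_s}\Big\}.$$
The minimizer $\xi_s$ is the unique solution of $\mathcal L_s\xi_s=(\xi_s-w_y)/\rho_s$, and it is smooth in $(s,x)$. By (13) and the definition of $\rho_s$,
$$Q'(s)=(\partial_sE_s)(\xi_s)-\int(\partial_s\rho_s)(\mathcal L_s\xi_s)^2\ge0.$$

Differentiating (10) in $y$ shows that $\xi_0=w_y-v_y$. Hence
$$Q(0)=-\int w_y\,\mathcal L_0\xi_0=-\int w_y\,\partial_y\mu_0.$$
Testing with $\xi=w_y$ gives $Q(1)\le E_1(w_y)=-\int w_y\,\partial_y\mu_1$. Since $Q(0)\le Q(1)$, we obtain (12). ∎

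## 5. Proof of Theorem 2

Multiplying $u$ by a constant, assume $1/k\le f\le k$, where $k=\sqrt K$. Then $P+1=2k/(k-1)$.

Let $\varrho=\frac12\operatorname{dist}(U',\partial U)$, and write
$$\mathcal B_u(X,X')=u(X)-u(X')-\nabla u(X')\cdot(X-X').$$
We use Caffarelli's interior theory ([3]; see [8]). There are $\alpha\in(0,1)$, $N\ge2$ and $c,C>0$, depending only on $n,\lambda,\Lambda,\varrho$, such that for $X,X'$ at distance at least $\varrho$ from $\partial U$, and for small $h$,
$$c|X-X'|^N\le\mathcal B_u(X,X')\le C|X-X'|^{1+\alpha},\qquad|\{\mathcal B_u(\cdot,X')<h\}|\le Ch^{n/2}.\tag{14}$$
Moreover, $u$ is smooth in $U$ if $f$ is.

We may assume that $f$ is smooth. Indeed, the solutions $u_j$ with mollified densities converge uniformly to $u$. The claimed estimate for $u_j$ bounds them in $W^{2,p}(U')$ for $p<P$. It also gives $\int_E\Delta u_j\le C|E|^{1-1/P}$ for all measurable $E\subset U'$. This passes to the weak limit and implies the claim for $u$.

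### Step 1: partial Legendre transform

Fix a point of $U'$, move it to the origin, and subtract the tangent plane there. Write $X=(z,x)\in\mathbb R\times\mathbb R^d$. By (14), there is $R\in(0,\varrho/16)$, depending only on the data, such that for $|y|,|x|\le4R$ the minimum
$$w(y,x)=\min_{|z|\le\varrho/2}\{u(z,x)-yz\}$$
is attained at an interior point. There $u_z=y$. The function $w$ is smooth, and $D_x^2w$ is the Schur complement of $u_{zz}$ in $D^2u$. Thus
$$m=-w_{yy}=\frac1{u_{zz}},\qquad\mu=\det D_x^2w=fm,\qquad dz\,dx=m\,dy\,dx.$$
Put $e=\min\{m,\mu\}$, so that $\max\{m,\mu\}\le ke$. Let $\mathcal Q_r=(-r,r)\times B_r$. We shall prove
$$|\{e<\tau\}\cap\mathcal Q_{R/2}|\le C\tau^{P-1}\qquad(\tau>0).\tag{15}$$

This implies the theorem. By (14), the map $(z,x)\mapsto(u_z,x)$ sends a ball of uniform radius about the origin into $\mathcal Q_{R/2}$. Within that ball,
$$|\{u_{zz}>t\}|\le\int_{\mathcal Q_{R/2}\cap\{m<1/t\}}m\,dy\,dx\le Ct^{-P}.$$
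The same holds in each coordinate direction, and $|D^2u|\le\Delta u$. A bounded number of such balls cover $U'$.

We record two properties of $w(y,\cdot)$. The quantity $\mathcal B_{w(y,\cdot)}(x,x')$ equals $\mathcal B_u(X,X')$ at the corresponding points, so
$$\mathcal B_{w(y,\cdot)}(x,x')\ge c|x-x'|^N.\tag{16}$$
Next, the section $S=\{\mathcal B_{w(y,\cdot)}(\cdot,x')<h\}$ lies in the projection of the convex set $\{\mathcal B_u(\cdot,X')<h\}$. For small $h$, that set contains a segment of length $ch^{1/(1+\alpha)}$ in the $z$ direction. Its volume is at least $1/n$ times this length times the volume of the projection. By (14), for $h\le h_0$,
$$|S|^2\le Ch^{d-1+\kappa_0},\qquad\kappa_0=\frac{2\alpha}{1+\alpha}\in(0,1).\tag{17}$$
Fix $0<\kappa\le\min\{\kappa_0,1/N\}$ such that $(P-1)/\kappa$ is not an integer.

Finally we extend $w$. Take $q=a(|x|^2-9R^2)$, with $a\ge1$ so large that $q<w-1$ on $B_{2R}$ and $q>w+1$ near $\partial B_{4R}$. Replace $w$ by a regularized maximum of $w$ and $q$, and continue it by $q$ outside $B_{4R}$. Then extend $w-q$ with period $10R$. The new $w$ satisfies the assumptions of Section 4 and is unchanged on $B_{2R}$. Decreasing $h_0$, we may assume by (16) that its sections of height at most $h_0$ centred in $B_R$ lie in $B_{2R}$.

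### Step 2: the envelope

Fix $R/2\le r_1<r_2\le R$, and let $r_1<r<\bar r:=(r_1+r_2)/2$. Constants may now depend on $r_1$ and $r_2$. Let $\tau\le\tau_0$, with $\tau_0$ small, and put $\delta=\tau^\kappa$, so that $r+2\delta<r_2$. Choose a smooth periodic $\nu$ with $0\le\nu\le\tau$, equal to $\tau$ on $B_r$ and supported in $B_{r+\delta}$ modulo periods.

Fix $y$. By Lemma 5, every sequence $\varepsilon\to0$ has a subsequence along which $v_\varepsilon\to v\ge0$ uniformly and $\mu^\varepsilon\to\tilde\mu$ weakly-$*$ in $L^\infty$. The convex function $\Gamma=w-v$ has Monge–Ampère measure $\tilde\mu\,dx$, and
$$\nu\le\tilde\mu\le\max\{\nu,\mu\},\qquad\tilde\mu=\nu\ \text{ on }\{v>0\}.\tag{18}$$
For the upper bound, apply Lemma 5 with $1/b$ approximating $(\mu-\nu)_+$ strictly from above.

We claim that
$$M:=\max v\le C\tau^{1+\kappa},\qquad v=0\ \text{ outside }B_{r+2\delta}\text{ modulo periods}.\tag{19}$$

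Assume $M>0$. At a maximum point of $v_\varepsilon$ we have $\nu+\varepsilon/v_\varepsilon\ge\mu$. So $v$ has a maximum point $x_0$ with $\nu(x_0)>0$, and we may take $x_0\in B_R$. Subtract the tangent plane of $w$ at $x_0$ from both $w$ and $\Gamma$. Put $h=\min\{M,h_0\}$ and $S=\{w<h\}$.

Let $\xi\in\mathbb R^d$ satisfy $\xi\cdot(x-x_0)\le h/2$ on $S$. By convexity, $\xi\cdot(x-x_0)\le\frac12\max\{h,w(x)\}$ everywhere. At a minimum point $x$ of $\Gamma(x)-\xi\cdot x$, comparison with $x_0$ gives
$$w(x)+(M-v(x))\le\xi\cdot(x-x_0)\le\tfrac12\max\{h,w(x)\}.$$
Both terms on the left are nonnegative, so $x\in S$ and $v(x)>0$.

Thus $\partial\Gamma(S\cap\{v>0\})$ contains $\frac h2(S-x_0)^\circ$, where $^\circ$ denotes the polar body. By John's lemma this set has volume at least $ch^d/|S|$. Now (18) and (17) give
$$h^d\le C\tau|S|^2\le C\tau h^{d-1+\kappa_0}.$$
Hence $h\le C\tau^{1/(1-\kappa_0)}\le C\tau^{1+\kappa}$. For small $\tau_0$ this forces $h=M$, which proves the first part of (19).

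Next suppose $v(x_1)>0$, and let $l$ be the tangent plane of $w$ at $x_1$. The set $\{\Gamma<l\}$ is nonempty and bounded, so it has positive Monge–Ampère measure. It is contained in $\{v>0\}$. By (18) it contains a point $x_2$ with $\nu(x_2)>0$, and at that point $\mathcal B_w(x_2,x_1)<M$.

After a translation by a period, $x_2\in B_{r+\delta}$. The function $\mathcal B_w(x_2,\cdot)$ increases along rays from $x_2$. So (16) gives
$$c\min\{R,|x_1-x_2|\}^N\le M\le C\tau^{1+\kappa}.$$
For small $\tau_0$ this implies $|x_1-x_2|\le\tau^{1/N}\le\delta$, and (19) is proved.

### Step 3: passing to the limit in Lemma 6

On $B_r$ we have $\tau\le\tilde\mu\le\max\{\tau,\mu\}$. Considering separately the cases $\mu<\tau$, $m<\tau\le\mu$ and $e\ge\tau$, we find
$$(m-\tau)(\tilde\mu-\mu)\le(\tau-e)_+(\max\{m,\mu\}-\tau)\le(\tau-e)_+(ke-\tau).\tag{20}$$
On $B_{r+2\delta}\setminus B_r$ we have $-\mu\le\tilde\mu-\mu\le(\tau-\mu)_+$, so
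$$(m-\tau)(\tilde\mu-\mu)\le k\tau^2\,\mathbf 1_{\{e<\tau\}}.\tag{21}$$
On the rest of $\mathbb T$, (19) gives $\tilde\mu=\mu$ a.e.

We next bound $I_\varepsilon$. Since $\mathcal L_s\le0$, the integral $\int v_\varepsilon\mu_s$ is nonincreasing in $s$. Therefore
$$0\le\int v_\varepsilon\mu_s\le\int v_\varepsilon\mu_0=\int\nu v_\varepsilon+\varepsilon|\mathbb T|.$$
Also $\varepsilon\log v_\varepsilon\to0$ uniformly, by Lemma 5. Along our subsequence it follows that $\limsup|I_\varepsilon|\le\tau\int v$ and $\int v\mu\le\tau\int v$. The second inequality implies $\int v\le2\int_{\{\mu<2\tau\}}v$. With (19), we get
$$\limsup|I_\varepsilon(y)|\le C\tau^{2+\kappa}\,|\{x\in B_{r_2}:e(y,x)<2\tau\}|.\tag{22}$$

Choose $\zeta\in C_c^\infty(-r_2,r_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $(-r_1,r_1)$. By Lemma 6,
$$0\le\int\Big(\zeta\int_{\mathbb T}(m-\tau)(\mu^\varepsilon-\mu)\,dx+|\zeta''|\,|I_\varepsilon|\Big)dy.$$
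By Lemma 5 the integrand is bounded uniformly in $y$ and $\varepsilon$. The right sides of (20)–(22) do not depend on the subsequence chosen for each $y$. So Fatou's lemma gives
$$0\le\iint_{\{|x|<r\}}\zeta\,(\tau-e)_+(ke-\tau)+k\tau^2\iint_{\{r\le|x|\le r+2\delta\}}\zeta\,\mathbf 1_{\{e<\tau\}}+C\tau^{2+\kappa}|\{e<2\tau\}\cap\mathcal Q_{r_2}|.\tag{23}$$

### Step 4: a differential inequality

Integrate (23) over $r\in(r_1,\bar r)$. A given $x$ belongs to the annulus only for a set of radii of length at most $2\delta=2\tau^\kappa$. So the second term is absorbed into the third. Put
$$\chi(y,x)=\zeta(y)\,\big|\{r\in(r_1,\bar r):r>|x|\}\big|,\qquad Y(\tau)=\iint\chi\,(\tau-e)_+^2 .$$
Since $(\tau-e)_+(ke-\tau)=(k-1)\tau(\tau-e)_+-k(\tau-e)_+^2$, we obtain
$$\tau Y'(\tau)-(P+1)Y(\tau)\ge-C\tau^{2+\kappa}\,|\{e<2\tau\}\cap\mathcal Q_{r_2}|\qquad(\tau\le\tau_0).\tag{24}$$

Suppose that $|\{e<\tau\}\cap\mathcal Q_{r_2}|\le C\tau^\beta$ for all $\tau>0$, where $\beta\ge0$ and $\beta+\kappa\ne P-1$. Then (24) gives $(\tau^{-P-1}Y)'\ge-C\tau^{\beta+\kappa-P}$. Integrating from $\tau$ to $\tau_0$, and using $Y(\tau_0)\le C$, we find
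$$Y(\tau)\le C(\tau^{P+1}+\tau^{\beta+\kappa+2}).$$
On the other hand, $Y(2\tau)\ge(\bar r-r_1)\,\tau^2\,|\{e<\tau\}\cap\mathcal Q_{r_1}|$. Hence
$$|\{e<\tau\}\cap\mathcal Q_{r_1}|\le C\tau^{\min\{P-1,\;\beta+\kappa\}}$$
for small $\tau$, and so for all $\tau>0$.

Start with $\beta=0$ on $\mathcal Q_R$, and apply this improvement $\lceil(P-1)/\kappa\rceil$ times, along equally spaced radii from $R$ to $R/2$. This proves (15), and with it Theorem 2. ∎
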